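\documentclass[reqno,11pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{cite}

\newcommand{\sour}{\mathop{\boldsymbol s}\nolimits}
\newcommand{\ran}{\mathop{\boldsymbol r}\nolimits}
\newcommand{\inv}{^{-1}}
\newcommand{\Tor}{\mathop{\mathrm{Tor}}\nolimits}
\newcommand{\Mat}{\mathop{\mathrm{Mat}}\nolimits}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}

\numberwithin{equation}{section}

\title{The Kurosh problem for algebras of ample groupoids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{22A22, 16S99, 16P90, 20J05}

\begin{document}

\begin{abstract}
We construct a minimal principal ample groupoid of homological dimension one whose algebra over every field of positive characteristic is algebraic. These algebras are finitely generated and simple. They have Gelfand--Kirillov dimension two, the least value possible for a counterexample to the Kurosh problem. In characteristic zero, by contrast, the algebra of an ample groupoid is algebraic only if it is locally finite.
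\end{abstract}

\maketitle

\section{Introduction}
An algebra over a field is \emph{algebraic} if each element generates a finite dimensional subalgebra, and \emph{locally finite} if each finite subset does. Kurosh asked whether the first property implies the second. Golod~\cite{Golod} showed that it does not. Over countable fields, Lenagan and Smoktunowicz~\cite{LS} found counterexamples of finite Gelfand--Kirillov dimension, and the bound on the dimension was lowered to $3$ in~\cite{LSY}. For group algebras the answer is positive in characteristic $0$, by a theorem of Herstein, whereas the case of positive characteristic is an old problem; see~\cite{Passman}.

Algebras of ample groupoids~\cite{St10} generalize group algebras, and several conditions are known to force them to be locally finite. Steinberg and van Wyk~\cite{SvW} proved that von Neumann regularity is one. Steinberg~\cite{St26} then showed that homological dimension $0$ is another, and that it characterizes the AF groupoids. We determine when algebraicity is such a condition. In positive characteristic it is not, and a single groupoid shows this for all fields at once, countable or not.

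\begin{theorema}
There is a minimal principal ample groupoid $\mathcal G$ of homological dimension $1$, with unit space a Cantor set, such that, for every field $K$ of positive characteristic:
\begin{enumerate}
\item $K\mathcal G$ is algebraic over $K$;
\item $K\mathcal G$ is finitely generated, infinite dimensional and simple;
\item $K\mathcal G$ has Gelfand--Kirillov dimension $2$.
\end{enumerate}
\end{theorema}

Neither dimension can be lowered. A groupoid of homological dimension $0$ has locally finite algebras by~\cite{St26}, and a finitely generated algebraic algebra of Gelfand--Kirillov dimension less than $2$ is finite dimensional (see Section~\ref{s:A}). Since algebraic algebras are strongly $\pi$-regular, Theorem~A also shows that regularity cannot be replaced by strong $\pi$-regularity in~\cite{SvW}. Taking $K$ finite, we see that every compact bisection of $\mathcal G$ has only finitely many distinct powers.

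In fact, we settle the question over every commutative unital ring $R$. Call an $R$-algebra \emph{integral} if each of its elements is a root of a monic polynomial over $R$ with zero constant term.

\begin{theoremb}
Let $R$ be a commutative unital ring.
\begin{enumerate}
\item If $R$ has characteristic $0$ and $\mathcal H$ is an ample groupoid, then $R\mathcal H$ is integral if and only if $\mathcal H$ has $\mathbb Q$-homological dimension $0$. For principal $\mathcal H$, this says that $\mathcal H$ is AF.
\item If $R$ has positive characteristic, then $R\mathcal G$ is integral for the groupoid $\mathcal G$ of Theorem~A.
\end{enumerate}
\end{theoremb}

The first part is the positivity argument familiar from group algebras, combined with~\cite{St26}. The work lies in the construction of $\mathcal G$. It is the groupoid of germs of a non-free action, and our results do not decide the problem for group algebras in positive characteristic.

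We build $\mathcal G$ from a sequence of wreath recursions, in the tradition of the algebras of Sidki~\cite{Sidki} and Bartholdi~\cite{Bartholdi}. The use of minimal groupoids to produce simple algebras of slow growth is due to Nekrashevych~\cite{Nek}. Our main tool is a finite graph, called a trap, across which the powers of an operator of bounded complexity cannot propagate in characteristic $p$. It is a linear analogue of the labyrinths that defeat finite automata~\cite{Budach}. Traps are obtained by playing exponentially many unknowns against polynomially many equations. A count of this kind underlies Golod's construction. Here the unknowns describe a covering of a Cayley graph, and the equations are solved by Chevalley's theorem.

Section~\ref{s:prelim} collects what we need about groupoids. Section~\ref{s:tiles} introduces the recursions, which we call tiles, and Section~\ref{s:traps} constructs the traps. The groupoid is assembled in Section~\ref{s:groupoid}. The last two sections prove Theorems~A and~B.

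\section{Groupoid algebras and homological dimension}\label{s:prelim}
We follow the conventions of~\cite{St26}. The source and range maps of an ample groupoid $\mathcal H$ are $\sour$ and $\ran$, and bisections are open. The groupoid is \emph{principal} if its isotropy groups are trivial, in which case it is Hausdorff. It is \emph{minimal} if all its orbits are dense, and \emph{AF} if it is a directed union of compact open principal subgroupoids.

Throughout, $R$ is a commutative unital ring. The algebra $R\mathcal H$ consists of the functions $\mathcal H\to R$ in the span of the characteristic functions $1_U$ of compact bisections, with product determined by $1_U1_V=1_{UV}$. Write $R^{(Y)}$ for the free $R$-module on a set $Y$. Then $R\mathcal H$ acts on $R^{(\mathcal H^0)}$ by
\begin{equation}\label{eq:action}
f\cdot x=\sum_{\sour(h)=x}f(h)\ran(h).
\end{equation}
If $\mathcal H$ is principal, this action is faithful, because an arrow is determined by its source and range.

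For a unitary left $\mathbb Z\mathcal H$-module $M$, put $H_k(\mathcal H,M)=\Tor_k^{\mathbb Z\mathcal H}(\mathbb Z\mathcal H^0,M)$. The \emph{homological dimension} of $\mathcal H$ is the supremum of the degrees in which these groups do not all vanish. Restricting to $\mathbb Q\mathcal H$-modules gives the \emph{$\mathbb Q$-homological dimension}. The next result combines~\cite[Theorems~A and~B]{St26} with~\cite[Proposition~3.4]{SvW}.

\begin{Thm}\label{t:known}
An ample groupoid $\mathcal H$ has homological dimension $0$ exactly when it is AF. Moreover, the following conditions are equivalent.
\begin{enumerate}
\item $\mathcal H$ has $\mathbb Q$-homological dimension $0$.
\item $\mathcal H$ is the union of a directed family of quasi-compact open subgroupoids.
\item Any finitely many compact bisections of $\mathcal H$ generate a finite inverse semigroup.
\end{enumerate}
\end{Thm}

Let $F$ be the free group on $a,b$. For a finite set $V$, we regard $V\times V$ as the pair groupoid.

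\begin{Lemma}\label{l:free}
If $F$ acts on a compact totally disconnected space $\Omega$ and $V$ is a nonempty finite set, then $(V\times V)\times(F\ltimes\Omega)$ has homological dimension at most $1$.
\end{Lemma}
\begin{proof}
Restriction to a full compact open subset of a compact unit space preserves homology with coefficients~\cite[Theorem~3.5]{St26}. We may therefore assume that $|V|=1$. The ring $A=\mathbb Z(F\ltimes\Omega)$ is isomorphic to $\mathbb ZF\otimes_{\mathbb Z}\mathbb Z\Omega$ as a left $\mathbb ZF$-module, and so is flat over $\mathbb ZF$. Also $\mathbb Z\otimes_{\mathbb ZF}A\cong\mathbb Z\Omega$ as right $A$-modules. Hence $\Tor_k^A(\mathbb Z\Omega,M)\cong H_k(F,M)$, which vanishes for $k\geq2$.
\end{proof}

We shall also pass to direct limits along maps that are not injective.

\begin{Lemma}\label{l:limit}
Let $A=\varinjlim A_n$ be a direct limit of unital rings, $N$ a right $A$-module and $M$ a left $A$-module. If $N$ and the $A_n$ are torsion-free as abelian groups, then $\Tor_k^A(N,M)\cong\varinjlim\Tor_k^{A_n}(N,M)$.
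\end{Lemma}
\begin{proof}
Take all tensor products over $\mathbb Z$. The bar resolution of $N$ over $A_n$ has terms $N\otimes A_n^{\otimes k}\otimes A_n$, which are flat by the hypothesis. Thus $\Tor^{A_n}_\bullet(N,M)$ is the homology of the complex $N\otimes A_n^{\otimes\bullet}\otimes M$, and the same holds for $A$. Tensor products and homology commute with direct limits.
\end{proof}

\section{Tiles}\label{s:tiles}
Put $S=\{a,a\inv,b,b\inv\}$. Let $W$ be the monoid obtained from $F$ by freely adjoining an idempotent $e$, and let $\Lambda=RW$ be its monoid algebra. The \emph{length} $|w|$ of $w\in W$ is its word length with respect to $S\cup\{e\}$. We also put $|0|=0$. For a finite set $X$, the matrix units of $\Mat_X(\Lambda)$ are written $\epsilon_{y,x}$. A matrix is \emph{monomial} if it has at most one nonzero entry in each row and in each column. The \emph{graph} of an $F$-set $X$ has an edge $(x,s)$ from $x$ to $sx$ for each $x\in X$ and $s\in\{a,b\}$.

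A \emph{tile} consists of a finite $F$-set $X$, two points $\mu,\nu\in X$, and elements $s|_x\in S\cup\{1\}$, for $s\in S$ and $x\in X$, with $s\inv|_{sx}=(s|_x)\inv$. We call $s|_x$ the \emph{section} of $s$ at $x$ and require the following.
\begin{enumerate}
\item[(T1)] The edges $(x,s)$ with $s|_x=1$ form a connected graph on $X$, and both $a$ and $b$ occur as sections.
\item[(T2)] The points $\mu,a\mu,\nu$ are distinct, and neither $a^2\mu$ nor $a\nu$ is among them.
\end{enumerate}
Let $e$ act trivially on $X$ and set
\[e|_x=\begin{cases}1,&\text{if}\ x\in\{\mu,a\mu\}\\ e,&\text{if}\ x=\nu\\ 0,&\text{otherwise.}\end{cases}\]
There is then an $R$-algebra homomorphism $\psi_X\colon\Lambda\to\Mat_X(\Lambda)$ with
\begin{equation}\label{eq:psi}
\psi_X(w)=\sum_{x\in X}w|_x\,\epsilon_{wx,x}
\end{equation}
for $w\in S\cup\{e\}$, because the matrices assigned to $s$ and $s\inv$ are mutually inverse and the one assigned to $e$ is idempotent. Formula~\eqref{eq:psi} holds for all $w\in W$ if we extend sections by the rule $(vw)|_x=v|_{wx}\,w|_x$. In particular, $\psi_X(w)$ is monomial, and its entries are elements of $W\cup\{0\}$ of length at most $|w|$. They lie in $F\cup\{0\}$ if $w\in F$.

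If $Y$ is an $F$-set, then so is $X\times Y$, via
\begin{equation}\label{eq:product}
g(x,y)=(gx,g|_x\,y).
\end{equation}
Its graph is obtained by placing a copy of $X$ at each vertex of $Y$. The edges with nontrivial section join the copies together.

\begin{Lemma}\label{l:onto}
Let $X$ be a tile, $x,x'\in X$ and $h\in F$. Then there is $g\in F$ with $gx=x'$ and $g|_x=h$.
\end{Lemma}
\begin{proof}
The triples $(gx,x,g|_x)$ form a subgroupoid of $(X\times X)\times F$. By (T1), it contains $(X\times X)\times\{1\}$, as well as triples with last entries $a$ and $b$. So it is the whole groupoid.
\end{proof}

Our first family of tiles shortens words. For $m\geq3$, let $C_m$ be the union of two cycles of length $4m$ with one common point $o$. The generator $a$ rotates the first cycle and fixes all other points, while $b$ rotates the second cycle and fixes all other points. The edge from $a^{2m}o$ to $a^{2m+1}o$ has section $a$, the edge from $b^{2m}o$ to $b^{2m+1}o$ has section $b$, and every other edge has section $1$. With $\mu=o$ and $\nu=a^mo$, this is a tile. It has $8m-1$ points.

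\begin{Lemma}\label{l:contract}
The tile $C_m$ has the following properties.
\begin{enumerate}
\item Every section of $w\in W$ has length at most $\lceil |w|/m\rceil$.
\item If $s\in S$ and either $sx=x$ or $x=\mu$, then $s|_x=1$.
\item Each $s\in S\cup\{e\}$ has a section outside $\{0,1\}$ at exactly one point.
\end{enumerate}
\end{Lemma}
\begin{proof}
Only (1) needs proof. By cutting $w$ into pieces, we may assume that $|w|\leq m$. A shortest word for $w$, applied letter by letter to $x$, traces a walk, and $w|_x$ is the product of the sections along it. A factor other than $0$ or $1$ arises only from crossing one of the two distinguished edges, or from applying $e$ at $\nu$. These three places are at distance at least $m$ from one another, and so at most one of them contributes. If it is $\nu$, then $w|_x\in\{0,e\}$. Suppose it is an edge. Once this edge is deleted, its endpoints are at distance $4m-1$. Hence successive crossings are in opposite directions, and their sections cancel. In all cases $w|_x$ has length at most $1$.
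\end{proof}

\section{Traps}\label{s:traps}
Fix a prime $p$ and an integer $d\geq1$. If $X$ is a finite $F$-set, let $\rho$ denote its permutation representation over $\mathbb F_p$. For a word $\sigma=s_1\cdots s_k$ in the alphabet $S$, not necessarily reduced, put
\[D_\sigma=(\rho(s_1)-1)\cdots(\rho(s_k)-1).\]
Given a family $\xi=(\xi_s)_{s\in S}$ of noncommuting variables, or of matrices, write $\xi_\sigma=\xi_{s_1}\cdots\xi_{s_k}$. For $x,y\in X$, define
\[P_{y,x}(\xi)=\sum_\sigma D_\sigma(y,x)\,\xi_\sigma,\]
where $D_\sigma(y,x)$ is the entry in row $y$ and column $x$. This series has zero constant term if $x\neq y$. The next lemma is the only place where positive characteristic is needed.

\begin{Lemma}\label{l:identity}
There are a finite $F$-set $X$ and points $x_0,x_1,x_2,x_3\in X$ with the following properties, where $y_i=ax_i$ and $Z_i=\{x_i,y_i\}$.
\begin{enumerate}
\item The twelve points $x_i,ax_i,a^2x_i$ are distinct.
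\item The graph of $X$ remains connected when the four edges $(x_i,a)$ are deleted.
\item $D_\sigma=0$ for all sufficiently long $\sigma$, so that each $P_{y,x}$ is a polynomial.
\item If $x\in Z_i$ and $y\in Z_j$ with $i\neq j$, then $P_{y,x}$ vanishes identically on $d\times d$ matrices over every commutative $\mathbb F_p$-algebra.
\end{enumerate}
\end{Lemma}
\begin{proof}
Let $n\geq3$ be a power of $p$, to be chosen large, and let $Q=(\mathbb Z/p\mathbb Z)\wr(\mathbb Z/n\mathbb Z)$. Map $F$ onto $Q$ by sending $a$ to a generator of $\mathbb Z/n\mathbb Z$ and $b$ to a generator of one factor of the base group. Let $F$ act on $Q$ by left multiplication. Then $|Q|=np^n$.

Let $I$ be the augmentation ideal of $\mathbb F_pQ$ and $J$ the kernel of the map $\mathbb F_pQ\to\mathbb F_p[\mathbb Z/n\mathbb Z]$. Then $I^n\subseteq J$. The ideal $J$ is generated by the augmentation ideal of the normal subgroup $(\mathbb Z/p\mathbb Z)^n$, whence $J^{pn}=0$. Thus $I^L=0$ for $L=pn^2$.

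The edge $\eta=(1,a)$ of the graph of $Q$ lies on a cycle, and so we can choose a spanning tree avoiding it. Let $\mathcal E$ consist of the edges other than $\eta$ that lie outside this tree. Then $|\mathcal E|=2|Q|-(|Q|-1)-1=|Q|$. Put $q=p^2\geq4$. Any function $c\colon\mathcal E\to\{0,1\}$, extended by zero to the other edges, defines an action of $F$ on $X=Q\times\mathbb Z/q\mathbb Z$ by
\[s(g,i)=(sg,i+c(g,s))\qquad(s\in\{a,b\}).\]
Take $x_i=(1,i)$, so that $y_i=(a,i)$. Then (1) holds because $1,a,a^2$ are distinct in $Q$. If $c\neq0$, then (2) holds as well: the lifts of the spanning tree connect each sheet $Q\times\{i\}$, and the lifts of an edge on which $c=1$ join each sheet to the next. It remains to verify (3) and to choose $c\neq0$ satisfying (4).

Let $B=\mathbb F_p[z]/(z^q-1)$ and $t=z-1$, so that $B=\mathbb F_p[t]/(t^q)$. Identify $\mathbb F_p^{(X)}$ with $B^{(Q)}$ by sending $(g,i)$ to $z^ig$. For $c\in\{0,1\}$ we have $z^c=1+ct$ and $z^{-c}=1-ctz\inv$. Therefore, as a $Q\times Q$ matrix over $B$,
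\[\rho(s)-1=N_s+tH_s(c)\qquad(s\in S).\]
Here $N_s$ is left multiplication by $s-1\in I$, and the entries of $H_s(c)$ are linear forms in the values of $c$. For the moment, regard these $|Q|$ values as commuting indeterminates, and put
\[\widetilde D_\sigma=(N_{s_1}+tH_{s_1}(c))\cdots(N_{s_k}+tH_{s_k}(c)).\]
In a nonzero term of the expansion of this product, at most $q-1$ factors have the form $tH_s(c)$. They divide the remaining factors into at most $q$ runs, each of length less than $L$. Consequently $\widetilde D_\sigma=0$ for $k\geq qL$, which proves (3). Moreover, the entries of $\widetilde D_\sigma$ have degree less than $q$ in $c$, and they do not involve $t$ when $c=0$.

Let $\Xi=(\Xi_s)_{s\in S}$ be generic $d\times d$ matrices, whose entries are $4d^2$ further commuting indeterminates. Consider the four matrices
\begin{equation}\label{eq:generic}
\sum_\sigma\widetilde D_\sigma(h,g)\,\Xi_\sigma\qquad(g,h\in\{1,a\}).
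\end{equation}
We ask that they not involve $t$. That is, in each of their entries, the coefficient of $t^i$ times any monomial in the entries of $\Xi$ should vanish for $1\leq i<q$. The monomials that occur have degree less than $qL$. So this is a system of at most $4d^2q(qL)^{4d^2}$ polynomial equations in $c$ over $\mathbb F_p$, each of degree less than $q$ and without constant term.

Substitute $c(f)=\gamma_f^{\,p-1}$ for $f\in\mathcal E$. The resulting system has $np^n$ unknowns, and the sum of the degrees of its nonzero equations is at most
\[4d^2pq^2(qpn^2)^{4d^2}.\]
For large $n$ this is less than $np^n$. Chevalley's theorem~\cite{Chevalley} says that polynomials without constant term over a finite field have a nonzero common zero if the number of variables exceeds the sum of their degrees. We thereby obtain a nonzero function $c\colon\mathcal E\to\{0,1\}$ for which the matrices~\eqref{eq:generic} do not involve $t$.

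For this $c$, the entry of $D_\sigma$ in row $(h,j)$ and column $(g,i)$ is the coefficient of $z^{j-i}$ in $\widetilde D_\sigma(h,g)$. Hence, for $g,h\in\{1,a\}$, the matrix $P_{(h,j),(g,i)}(\Xi)$ is the coefficient of $z^{j-i}$ in~\eqref{eq:generic}, and so is zero if $i\neq j$. Specializing $\Xi$ gives (4).
\end{proof}

We turn $X$ into a tile by redirecting four edges. Change the action of $a$ at $x_0,x_1,x_2,x_3$, and assign sections, as follows:
\[\begin{array}{c|cccc}x&x_0&x_1&x_2&x_3\\ \hline ax&y_1&y_0&y_3&y_2\\ a|_x&a&a\inv&b&b\inv\end{array}\]
All other edges are unchanged and have section $1$. Put $\mu=x_0$ and $\nu=x_2$, so that $a\mu=y_1$ and $a\nu=y_3$. Conditions (T1) and (T2) follow from parts (2) and (1) of Lemma~\ref{l:identity}, respectively. We call this tile the \emph{trap} $T(p,d)$. Each element of $S\cup\{e\}$ has a section outside $\{0,1\}$ at no more than $4$ of its points.

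\begin{Prop}\label{p:trap}
Let $R$ be a commutative $\mathbb F_p$-algebra and $V$ a finite set. Let
\[u=u_1\otimes1+u_e\otimes e+\sum_{s\in S}u_s\otimes s\in\Mat_V(R)\otimes_R\Lambda,\]
and suppose that the matrices $u_s$, with $s\in S$, vanish outside a common set of fewer than $d$ columns. Put $T=T(p,d)$ and $u'=(\mathrm{id}\otimes\psi_T)(u)$. Then every entry of every power of $u'$ is an $R$-linear combination of elements of $W$ of length at most $3$.
\end{Prop}
\begin{proof}
Keep $\rho$ for the permutation representation on $X$ before the edges were redirected, and put
\[v=u_1\otimes1+\sum_{s\in S}u_s\otimes\rho(s)\in\Mat_{V\times X}(R).\]
We first claim that, if $i\neq j$, all powers of $v$ vanish in the positions with row in $V\times Z_j$ and column in $V\times Z_i$.

Work over $R[[\lambda]]$. Put $U=u_1+\sum_{s\in S}u_s$, $G=(1-\lambda U)\inv$ and $\xi_s=\lambda Gu_s$. Then
\[1-\lambda v=(G\inv\otimes1)\Bigl(1-\sum_{s\in S}\xi_s\otimes(\rho(s)-1)\Bigr),\]
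and so
\[\sum_{k\geq0}\lambda^kv^k=\sum_\sigma\xi_\sigma G\otimes D_\sigma.\]
The block of this matrix indexed by $y\in Z_j$ and $x\in Z_i$ is $P_{y,x}(\xi)G$. The $\xi_s$ vanish outside a set $V_0$ of fewer than $d$ columns. Fix $r\in V$. Row $r$ of a nonempty product $\xi_\sigma$ is supported in $V_0$, and can be computed from the principal submatrices of the $\xi_s$ on $V_0\cup\{r\}$. These have size at most $d$, and $P_{y,x}$ has no constant term. By Lemma~\ref{l:identity}(4), row $r$ of $P_{y,x}(\xi)$ is zero. This proves the claim.

Put $g_0=1$, $g_1=a$, $g_2=1$, $g_3=b$ and $Z=Z_0\cup\cdots\cup Z_3$. Let $\mathfrak A$ consist of the matrices in $\Mat_{V\times X}(\Lambda)$ that are supported on the rows and columns indexed by $V\times Z$ and satisfy the following condition. An entry with row in $V\times Z_j$ and column in $V\times Z_i$ lies in
\[g_j(R+Re)g_i\inv\]
if $i,j$ both belong to $\{0,1\}$ or both belong to $\{2,3\}$, and is zero otherwise. As $R+Re$ is a ring, $\mathfrak A$ is closed under sums and products. Its matrices involve only elements of $W$ of length at most $3$. If $\Pi$ is the diagonal projection onto $V\times Z$, then the claim gives $\Pi v^k\Pi\in\mathfrak A$ for all $k\geq0$.

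Next we check that
\[\Delta=u'-v=u_e\otimes\psi_T(e)+\sum_{s\in S}u_s\otimes(\psi_T(s)-\rho(s))\]
belongs to $\mathfrak A$. Indeed, $\psi_T(b^{\pm1})=\rho(b^{\pm1})$, while
\begin{align*}
\psi_T(e)&=\epsilon_{x_0,x_0}+\epsilon_{y_1,y_1}+e\,\epsilon_{x_2,x_2},\\
\psi_T(a)-\rho(a)&=a\,\epsilon_{y_1,x_0}+a\inv\epsilon_{y_0,x_1}+b\,\epsilon_{y_3,x_2}+b\inv\epsilon_{y_2,x_3}-\sum_{i=0}^3\epsilon_{y_i,x_i},\\
\psi_T(a\inv)-\rho(a\inv)&=a\inv\epsilon_{x_0,y_1}+a\,\epsilon_{x_1,y_0}+b\inv\epsilon_{x_2,y_3}+b\,\epsilon_{x_3,y_2}-\sum_{i=0}^3\epsilon_{x_i,y_i}.
\end{align*}

A power of $u'=v+\Delta$ is the sum of a power of $v$ and of terms
\[v^{k_0}\bigl(\Delta v^{k_1}\Delta\cdots v^{k_{r-1}}\Delta\bigr)v^{k_r}.\]
Since $\Delta=\Pi\Delta\Pi$, the factor in parentheses lies in $\mathfrak A$. The two outer factors have entries in $R$, and the proposition follows.
\end{proof}

\section{Construction of the groupoid}\label{s:groupoid}
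Let $p_1,p_2,\ldots$ be a sequence of primes in which every prime occurs infinitely often, and put $T_j=T(p_j,5^j)$. Choose integers $3\leq m_1<m_2<\cdots$ with
\begin{equation}\label{eq:sparse}
m_j\geq|T_1|\cdots|T_j|.
\end{equation}
Let $X_1,X_2,\ldots$ be the sequence of tiles obtained from $C_3,C_4,C_5,\ldots$ by inserting $T_j$ immediately after $C_{m_j}$ for each $j$. The marked points of $X_n$ are $\mu_n,\nu_n$.

Put $V_n=X_1\times\cdots\times X_n$. Applying $\psi_{X_1},\ldots,\psi_{X_n}$ in turn, entry by entry, gives a homomorphism
\[\psi_n\colon\Lambda\to\Mat_{V_n}(\Lambda).\]
Let $\delta_n$ be the product of those $m$ for which $C_m$ is among $X_1,\ldots,X_n$. Note that $\delta_n\to\infty$.

\begin{Lemma}\label{l:level}
Let $w\in W$. Then $\psi_n(w)$ is monomial, and its entries are elements of $W\cup\{0\}$ of length at most $\lceil|w|/\delta_n\rceil$. If exactly $j$ of $X_1,\ldots,X_n$ are traps, then at most $4^j|w|$ of these entries lie outside $\{0,1\}$.
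\end{Lemma}
\begin{proof}
The first assertion follows from Lemma~\ref{l:contract}(1), since no tile increases length. For $w\in S\cup\{e\}$, the second follows by induction on $n$, using Lemma~\ref{l:contract}(3) and the corresponding bound $4$ for traps. In a product of monomial matrices, each nonzero entry is a product of one entry from each factor, and each entry of a factor is used at most once. So the number of entries outside $\{0,1\}$ is subadditive, which gives the general case.
\end{proof}

For $n\geq0$, let $O_n$ be the set of sequences $(x_{n+1},x_{n+2},\ldots)$ with $x_k\in X_k$ and $x_k=\mu_k$ for all large $k$. Along any such sequence, the successive sections of $s\in S$ are eventually $1$, by Lemma~\ref{l:contract}(2). Hence the recursive rule~\eqref{eq:product}, applied to $O_{n-1}=X_n\times O_n$, defines an action of $F$ on each $O_n$. Let $E_n\subseteq O_n$ consist of the sequences in which the first term $x_k$ different from $\nu_k$ belongs to $\{\mu_k,a\mu_k\}$. Then
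\begin{equation}\label{eq:E}
E_{n-1}=\bigl(\{\mu_n,a\mu_n\}\times O_n\bigr)\cup\bigl(\{\nu_n\}\times E_n\bigr).
\end{equation}
This is the usual device for building Toeplitz sequences. Its purpose is to make our algebra finitely generated. Let $\mathcal B_n$ be the boolean algebra of subsets of $O_n$ generated by the $F$-translates of $E_n$.

\begin{Lemma}\label{l:boolean}
The members of $\mathcal B_{n-1}$ are precisely the sets $\bigcup_{x\in X_n}\{x\}\times A_x$ with all $A_x\in\mathcal B_n$.
\end{Lemma}
\begin{proof}
These sets form an $F$-invariant boolean algebra containing $E_{n-1}$, and so they include all of $\mathcal B_{n-1}$. Conversely, (T2) and~\eqref{eq:E} give $E_{n-1}\cap a\inv E_{n-1}=\{\mu_n\}\times O_n$. Translating, we find that $\{x\}\times O_n\in\mathcal B_{n-1}$ for all $x\in X_n$, and hence that $\{\nu_n\}\times E_n\in\mathcal B_{n-1}$. By Lemma~\ref{l:onto}, the translates of this last set include $\{x\}\times hE_n$ for all $x\in X_n$ and $h\in F$.
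\end{proof}

Let $\Omega_n$ be the Stone space of $\mathcal B_n$, with the induced action of $F$. We write $E_n$ also for the corresponding clopen set. By Lemma~\ref{l:boolean}, $\Omega_{n-1}=X_n\times\Omega_n$, and formulas~\eqref{eq:product} and~\eqref{eq:E} remain valid with $\Omega_n$ in place of $O_n$. Put $\Omega=\Omega_0$. Then $\Omega=V_n\times\Omega_n$ for each $n$, and $g\in F$ acts by
\[g(v,\omega)=(gv,g|_v\,\omega),\]
where $g|_v\in F$ is the nonzero entry in column $v$ of $\psi_n(g)$, and $gv$ is its row. We call the sets $\{v\}\times\Omega_n$ \emph{cylinders}. By induction on $n$, the conclusion of Lemma~\ref{l:onto} holds with $V_n$ in place of $X$.

Define $\mathcal G$ to be the groupoid of germs of the action of $F$ on $\Omega$. It is ample: the germs of a given $g\in F$ at the points of a clopen set form a compact bisection, and these bisections are a basis for the topology.

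\begin{Lemma}\label{l:fixed}
Let $g\in F$. For all sufficiently large $n$, every $v\in V_n$ with $gv=v$ satisfies $g|_v=1$.
\end{Lemma}
\begin{proof}
Choose $k$ such that $\delta_k\geq|g|$ and $X_{k+1}$ is one of the tiles $C_m$. By Lemma~\ref{l:level}, all sections of $g$ at points of $V_k$ lie in $S\cup\{1\}$. If $g$ fixes $(v,x)\in V_k\times X_{k+1}$, then $g|_v$ fixes $x$, and so $g|_{(v,x)}=1$ by Lemma~\ref{l:contract}(2). The conclusion thus holds for $n=k+1$, and hence for all larger $n$.
\end{proof}

\begin{Prop}\label{p:minimal}
The groupoid $\mathcal G$ is principal and minimal, $\Omega$ is a Cantor set, and $\mathcal G$ is not AF.
\end{Prop}
\begin{proof}
By Lemma~\ref{l:fixed}, an element of $F$ that fixes a point of $\Omega$ is the identity on a cylinder containing that point. So $\mathcal G$ is principal.

For $g\in F$, the matrix $\psi_n(geg\inv)$ is diagonal and idempotent. When $n$ is large, its entries have length at most $1$, and so lie in $\{0,1,e\}$. Accordingly, the fiber of $gE_0$ over each $v\in V_n$ is $\emptyset$, $\Omega_n$ or $E_n$. Any clopen set $A\subseteq\Omega$ is a boolean combination of finitely many sets $gE_0$. Hence, for large $n$, each fiber of $A$ is one of $\emptyset$, $E_n$, $\Omega_n\setminus E_n$ and $\Omega_n$. Now $E_n$ contains $\{\mu_{n+1}\}\times\Omega_{n+1}$, and its complement contains $\{a^2\mu_{n+1}\}\times\Omega_{n+1}$. So $A$ contains a cylinder if it is nonempty. As $F$ is transitive on each $V_n$, every orbit meets every cylinder, and $\mathcal G$ is minimal.

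The space $\Omega$ is infinite, compact, metrizable and totally disconnected. By minimality it has no isolated points, and all orbits are infinite. Finally, $\mathcal G$ is generated by the compact set of germs of elements of $S$. If it were AF, it would therefore be compact, and its orbits would be finite.
\end{proof}

\begin{Prop}\label{p:hd}
The groupoid $\mathcal G$ has homological dimension $1$.
\end{Prop}
\begin{proof}
The dimension is not $0$, by Theorem~\ref{t:known} and Proposition~\ref{p:minimal}. Put $\mathcal G_n=(V_n\times V_n)\times(F\ltimes\Omega_n)$. Its unit space is $\Omega$, and its arrow $(v',v,h,\omega)$ goes from $(v,\omega)$ to $(v',h\omega)$. In particular, $\mathcal G_0=F\ltimes\Omega$. Define $\mathcal G_n\to\mathcal G_{n+1}$ by
\[(v',v,h,(x,\omega))\mapsto((v',hx),(v,x),h|_x,\omega).\]
By Lemma~\ref{l:onto} for $V_n$, each map $(v,\omega)\mapsto(v',h\omega)$ is the restriction to a cylinder of an element of $F$. Taking germs therefore defines compatible homomorphisms $\mathcal G_n\to\mathcal G$. All these homomorphisms are local homeomorphisms and restrict to the identity on $\Omega$. Summation over fibers gives surjective ring homomorphisms
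\[\mathbb Z\mathcal G_0\to\mathbb Z\mathcal G_1\to\cdots\to\mathbb Z\mathcal G,\]
compatible with the actions on $\mathbb Z\Omega$.

We claim that $\mathbb Z\mathcal G=\varinjlim\mathbb Z\mathcal G_n$. Suppose that $f\in\mathbb Z\mathcal G_0$ maps to $0$ in $\mathbb Z\mathcal G$. It is supported on $A\times\Omega$ for some finite $A\subseteq F$. Choose $n$ so that Lemma~\ref{l:fixed} applies to all elements of $A\inv A$. Then any two arrows in $A\times\Omega$ with the same source and range have the same image in $\mathcal G_n$. So the image of $A\times\Omega$ in $\mathcal G_n$ maps injectively to $\mathcal G$, and $f$ is already $0$ in $\mathbb Z\mathcal G_n$. This proves the claim.

Lemmas~\ref{l:limit} and~\ref{l:free} now give $H_k(\mathcal G,M)\cong\varinjlim H_k(\mathcal G_n,M)=0$ for all $k\geq2$ and all $M$.
\end{proof}

\section{Proof of Theorem~A}\label{s:A}
The following lemma lets us compute in $R\mathcal G$ with matrices over $\Lambda$.

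\begin{Lemma}\label{l:factor}
There is a surjective $R$-algebra homomorphism $\pi\colon\Lambda\to R\mathcal G$ with $\ker\psi_n\subseteq\ker\pi$ for all $n$.
\end{Lemma}
\begin{proof}
Send $g\in F$ to the characteristic function of the set of all its germs, and send $e$ to $1_{E_0}$. The translates of $E_0$ generate the clopen subsets of $\Omega$, and so the image contains $1_A$ for every clopen $A$. Every compact bisection is a finite disjoint union of sets of germs of an element of $F$ over a clopen set. Thus the functions $\pi(g)1_A$ span $R\mathcal G$, and $\pi$ is onto.

Let $\Lambda$ act on $R^{(\Omega_n)}$, with $F$ permuting the basis and $e$ acting as the projection onto $R^{(E_n)}$. By~\eqref{eq:product} and~\eqref{eq:E}, the action~\eqref{eq:action} of $\pi(u)$ on $R^{(\Omega)}=R^{(V_n)}\otimes_RR^{(\Omega_n)}$ is given by the matrix $\psi_n(u)$ when $u\in S\cup\{e\}$, and hence for all $u\in\Lambda$. Since $\mathcal G$ is principal, the action~\eqref{eq:action} is faithful. So $\psi_n(u)=0$ implies $\pi(u)=0$.
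\end{proof}

\begin{Thm}\label{t:integral}
Let $p$ be a prime and $R$ a commutative $\mathbb F_p$-algebra. Then $R\mathcal G$ is integral over $R$.
\end{Thm}
\begin{proof}
Let $u=\sum_{w\in A}r_ww\in\Lambda$, where $A\subseteq W$ is finite. We must show that $\pi(u)$ is integral. After replacing $R$ by the subring generated by the $r_w$, we may assume that $R$ is noetherian. Put $\ell=\sum_{w\in A}|w|$. Choose $j$ with $p_j=p$, and let $n$ be such that $X_{n+1}=T_j$. By taking $j$ large, we can arrange that
\[\delta_n\geq\ell\qquad\text{and}\qquad4^{j-1}\ell<5^j.\]
By Lemma~\ref{l:level}, the entries of $\psi_n(u)$ are linear combinations of elements of $\{1,e\}\cup S$, and fewer than $5^j$ of them lie outside $R$. So Proposition~\ref{p:trap} applies to $\psi_n(u)$ and the trap $T_j=T(p,5^j)$. It shows that all powers of $\psi_{n+1}(u)$ lie in one finitely generated $R$-module. As $R$ is noetherian, some positive power of $\psi_{n+1}(u)$ is a linear combination of lower positive powers. By Lemma~\ref{l:factor}, the same relation holds for $\pi(u)$.
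\end{proof}

\begin{Prop}\label{p:growth}
For any field $K$, the Gelfand--Kirillov dimension of $K\mathcal G$ is at most $2$.
\end{Prop}
\begin{proof}
Let $\gamma(r)$ be the dimension of the span of the elements $\pi(w)$ with $|w|\leq r$. We must show that $\gamma(r)\leq r^{2+o(1)}$. Given $r>3$, choose $m\geq4$ with $(m-1)!/2<r\leq m!/2$, and let $n$ be such that $X_n=C_m$. Then $\delta_n=m!/2\geq r$. By Lemma~\ref{l:level}, if $|w|\leq r$, the entries of $\psi_n(w)$ lie in the span of the six elements of $\{1,e\}\cup S$. Hence $\gamma(r)\leq6|V_n|^2$ by Lemma~\ref{l:factor}.

By~\eqref{eq:sparse}, the product of the sizes of the traps that precede $C_m$ is at most $m$. Therefore
\[|V_n|\leq m\,8^m\,m!\leq2m^28^m\,r.\]
Since $r>(m-1)!/2$, we have $m=o(\log r)$, and so $2m^28^m=r^{o(1)}$.
\end{proof}

\begin{proof}[Proof of Theorem~A]
The assertions about $\mathcal G$ itself are Propositions~\ref{p:minimal} and~\ref{p:hd}. Let $K$ be a field of positive characteristic. Then $K\mathcal G$ is algebraic by Theorem~\ref{t:integral} and finitely generated by Lemma~\ref{l:factor}. It is infinite dimensional because it contains the locally constant functions on a Cantor set. It is simple because the algebra of a minimal effective Hausdorff ample groupoid over any field is simple~\cite{St16}, and principal groupoids are effective and Hausdorff.

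Suppose that $K\mathcal G$ had Gelfand--Kirillov dimension less than $2$. By Bergman's gap theorem~\cite[Theorem~2.5]{KL}, the dimension would be at most $1$. A finitely generated algebra of dimension at most $1$ satisfies a polynomial identity~\cite{SSW}, and a finitely generated algebraic algebra with a polynomial identity is finite dimensional~\cite{Kaplansky}. This is a contradiction. By Proposition~\ref{p:growth}, the dimension is exactly $2$.
\end{proof}

\section{Proof of Theorem~B}
In characteristic $0$, paths cannot cancel as they do in a trap. The next proposition makes this precise. It does not require the groupoid to be Hausdorff.

\begin{Prop}\label{p:zero}
Let $R$ have characteristic $0$ and let $\mathcal H$ be an ample groupoid with $R\mathcal H$ integral. Then any finitely many compact bisections generate a quasi-compact open subgroupoid of $\mathcal H$.
\end{Prop}
\begin{proof}
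Let $U_1,\ldots,U_r$ be compact bisections. We may assume that this family is closed under inversion. Put $C=U_1\cup\cdots\cup U_r$ and $u=1_{U_1}+\cdots+1_{U_r}$, and write $C^k$ for the set of products of $k$ elements of $C$. The value of $u^k$ at an arrow $h$ is the image in $R$ of the number of sequences $(i_1,\ldots,i_k)$ with $h\in U_{i_1}\cdots U_{i_k}$. Since $\mathbb Z$ embeds in $R$, this value is nonzero exactly when $h\in C^k$.

By integrality, there is $n$ such that every positive power of $u$ is a linear combination of $u,\ldots,u^n$. So the subgroupoid $\bigcup_{k\geq1}C^k$ generated by $C$ is equal to $C\cup\cdots\cup C^n$. This is a finite union of compact bisections, and hence is quasi-compact and open.
\end{proof}

\begin{proof}[Proof of Theorem~B]
Let $R$ have characteristic $0$. If $R\mathcal H$ is integral, then the subgroupoids in Proposition~\ref{p:zero} form a directed family with union $\mathcal H$. By Theorem~\ref{t:known}, $\mathcal H$ has $\mathbb Q$-homological dimension $0$.

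Conversely, suppose that $\mathcal H$ has $\mathbb Q$-homological dimension $0$, and let $u=\sum r_i1_{U_i}$ with the $U_i$ compact bisections. By Theorem~\ref{t:known}, the $U_i$ generate a finite semigroup. The powers of $u$ therefore lie in a finitely generated module over the noetherian subring generated by the $r_i$, and so $u$ is integral. A principal groupoid is Hausdorff, and so for principal $\mathcal H$ condition (2) of Theorem~\ref{t:known} says that $\mathcal H$ is AF. This proves (1).

Now let $R$ have characteristic $N=\prod_pp^{k_p}>0$, and let $u\in R\mathcal G$. For each prime $p$ dividing $N$, apply Theorem~\ref{t:integral} to $(R/pR)\mathcal G\cong R\mathcal G/pR\mathcal G$. We obtain a monic polynomial $f_p$ over $R$ with $f_p(u)\in pR\mathcal G$. Then
\[u\prod_{p\mid N}f_p(u)^{k_p}\in NR\mathcal G=0,\]
and so $u$ is integral. This proves (2).
\end{proof}

\end{document}
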